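# Conformal nets in four and more dimensions are generated by Wightman fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conformally covariant Haag–Kastler net in spacetime dimension $d\ge4$ is generated by pointlike Wightman fields, and that these fields are in bijection with the vectors of bounded conformal energy. We assume no phase space condition, stress tensor or discreteness of the spectrum. We also prove, without conformal symmetry, that in $d\ge4$ every Wightman field associated with a local net satisfies polynomial $H$-bounds. Both results hold for chiral nets as well. They follow from one inequality, which bounds a sharply localized operator by its action on the vacuum.

## 1. The problem and previous results

Two old questions concern the relation between local algebras and Wightman fields.

1. Does a conformally covariant net come from Wightman fields?
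2. Does a Wightman field associated with a net satisfy $\|(1+H)^{-\ell}\phi(0)(1+H)^{-\ell}\|<\infty$ for some $\ell$?

**Chiral theories.** Fredenhagen and Jörß [FJ] constructed closable fields generating a Möbius covariant net, but no common invariant domain. Jörß [J] constructed Wightman functions, but could not identify them with those fields. Carpi, Kawahigashi, Longo and Weiner [CKLW, Conjecture 9.4] conjectured that every diffeomorphism covariant net comes from an energy-bounded, strongly local vertex operator algebra. Henriques and Tener proved this in [HT1, HT2, HT3]; the energy bounds are [HT3, Theorem 5.10]. Their method uses Virasoro symmetry, which is not available in higher dimensions.

**Higher dimensions.** Buchholz and Fredenhagen [BF] constructed a field in dilation invariant theories containing massless particles. Fredenhagen and Hertel [FH] characterized the $H$-bounded fields of a net, without proving that nontrivial ones exist. Bostelmann [B1, B2] determined the field content and obtained operator product expansions, assuming a "microscopic phase space condition" which he verified for free fields. Bostelmann, D'Antoni and Morsella [BDM] assume a stronger version. Energy bounds follow from strengthened Euclidean axioms [DF]. In general they, or weakened forms of them, have been a hypothesis [FH, DSW, BY].

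To my knowledge both questions were open for $d\ge4$. We answer both affirmatively. In the chiral case we remove the assumption of diffeomorphism covariance and allow infinite multiplicities.

**Method.** We use the key idea of [BDM]: a renormalized field is a weak limit of bounded operators localized at scales $r\to0$, controlled by the scale-adapted energy damping $(1+rH)^{-1}$. In [BDM] this control comes from the assumed phase space condition. We derive it from locality and positivity of energy, by proving an estimate whose constants are the same for all nets. Such an estimate holds at every scale and can be iterated.

## 2. Setting and results

Throughout, $d\ge4$ or $d=1$. Write $x=(t,y)\in\mathbb R\times\mathbb R^{d-1}$, $|x|=|t|+|y|$ and $O_r=\{|x|<r\}$. Double cones are the sets $x+O_r$. The case $d=1$ is the chiral one, in which disjoint intervals count as spacelike separated.

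A **vacuum net** is an isotone, local family of von Neumann algebras $\mathfrak A(O)$ on a Hilbert space $\mathcal H$. It is covariant under translations $U(x)=e^{i(tH-y\cdot\mathbf P)}$ with $H\ge|\mathbf P|$. The invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for $\bigcup_O\mathfrak A(O)$. We write
$$\mathfrak A(r)=\mathfrak A(O_r),\quad \omega=\langle\Omega,\cdot\,\Omega\rangle,\quad P_E=1_{[0,E]}(H),\quad R_r=(1+rH)^{-1},\quad R=R_1,$$
and $D=\bigcap_k\operatorname{Dom}H^k$. Further, $A(x)=U(x)AU(x)^*$, $A(f)=\int f(x)A(x)\,dx$ and $U(f)=\int f(x)U(x)\,dx$.

A **form** is a sesquilinear form $\phi$ on $D$ with $\|\phi\|_\ell:=\|R^\ell\phi R^\ell\|<\infty$ for some $\ell\in\mathbb N$. Put $\|\phi\|_{\ell,r}=\|R_r^\ell\phi R_r^\ell\|$. We regard $\phi\Omega$ as a functional on $D$.

A bounded operator $B$ is **smooth** if $x\mapsto B(x)$ is norm smooth. Then $B$ and $B^*$ preserve $D$. For $r\ge0$, a form is **$r$-local** if
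$$\langle B^*\psi,\phi\chi\rangle=\langle\psi,\phi B\chi\rangle\qquad(\psi,\chi\in D)$$
for all $r'>r$ and all smooth $B\in\mathfrak A(r')'$.

Let $\Phi$ be the space of $0$-local forms. By Lemma 1 below, the maps $f\mapsto\phi(f)$ with $\phi\in\Phi$ are Wightman fields: they are tempered, translation covariant and mutually local on the common invariant domain $D$.

A **conformal net** is a vacuum net that is conformally covariant in the sense of [BGL]. Thus $U$ extends to the universal cover $G$ of the conformal group and fixes $\Omega$, and the net extends covariantly to all regions $gO_1$. For $d=1$ this means Möbius covariance. Let $Q\subset G$ be the stabilizer of the origin, and let $D_G\subset D$ be the space of smooth vectors for $G$. Let $L=\frac12(H+K)\ge0$ be the conformal Hamiltonian, where $K$ generates special conformal transformations in the time direction. For $S\in\mathbb N$ put
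$$\Pi_S=1_{[0,S]}(L),\qquad \mathcal H_S=\Pi_S\mathcal H,\qquad \mathcal H_{\rm fin}=\bigcup_S\mathcal H_S .$$

**Theorem A.** *For every conformal net there is a linear bijection $\eta\mapsto\phi_\eta$ from $\mathcal H_{\rm fin}$ onto $\Phi$ with the following properties.*

1. *Each $\mathfrak A(O)$ is generated by the closures of the operators $\phi_\eta(f)$ with $\operatorname{supp}f\subset O$.*
2. *There is a representation $\pi$ of $Q$ on $\mathcal H_{\rm fin}$, preserving each $\mathcal H_S$, with $U(h)\phi_\eta U(h)^*=\phi_{\pi(h)\eta}$ on $D_G$. Dilation by $\lambda$ acts as $\lambda^L$.*
3. *$\|P_E\phi_\eta P_E\|\le C\|E^L\eta\|$ for $\eta\in\mathcal H_S$ and $E>0$.*
4. *There is a normal linear map $\xi:\mathfrak A(1)\to\mathcal H$ such that*
$$\|A-\phi_{\Pi_S\xi(A)}\|_\ell\le Cr^S\|A\|\qquad(A\in\mathfrak A(r),\ r\le1).$$

*The constants $C$ and $\ell$ depend only on $d$ and $S$.*

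Now let $\mathfrak A$ be any vacuum net. Let $\Psi$ be a hermitian, tempered, translation covariant field on a dense domain $D_0\ni\Omega$ that is invariant under the field and the translations. Call $\Psi$ **associated** with $\mathfrak A$ if
$$\langle\Psi(\bar f)\psi,B\chi\rangle=\langle\psi,B\Psi(f)\chi\rangle\qquad(\operatorname{supp}f\subset O,\ B\in\mathfrak A(O)',\ \psi,\chi\in D_0).$$
This holds in particular if the closure of $\Psi(f)$ is affiliated with $\mathfrak A(O)$. Write $\|\Psi(f)\Omega\|^2=\int|\hat f|^2d\mu$, where $\hat f(p)=\int f(x)e^{ipx}dx$. By temperedness,
$$\nu_m^2:=\int(1+p^0)^{-2m}d\mu(p)$$
is finite for some $m\in\mathbb N$.

**Theorem B.** *If $\Psi$ is associated with a vacuum net and $\nu_m<\infty$, there is $\phi\in\Phi$ with $\Psi(f)=\phi(f)$ on $D\cap D_0$ and*
$$\|\phi\|_{m+1}\le C(d,m)\,\nu_m .$$

In particular $D\cap D_0$ is invariant, so it contains all vectors $\Psi(f_1)\cdots\Psi(f_n)\Omega$. By (3) below, every $n$-point function is then bounded by $\nu_m^n$ times a model-independent norm of the test functions.

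**Theorem C.** *For $m\in\mathbb N$ there is $C=C(d,m)$ such that, in every vacuum net, each $r$-local form with $0<r\le1$ and $\|\phi\|_{m+1}<\infty$ satisfies*
$$\|\phi\|_{m+1}\le C\big(\|R^m\phi\Omega\|+r^{m+1/2}\|\phi\|_{m+1,r}\big).\tag{1}$$
*Moreover, every $\phi\in\Phi$ satisfies*
$$\|\phi\|_{m+1}\le C\|R^m\phi\Omega\|.\tag{2}$$

For $\phi=A\in\mathfrak A(r)$, the last norm in (1) is at most $\|A\|$. By (2), an element $\phi\in\Phi$ is determined by the vector $e^{-2H}\phi\Omega$.

We will often **rescale**. The family $O\mapsto\mathfrak A(\rho O)$ is a vacuum net with Hamiltonian $\rho H$. So an inequality valid for all vacuum nets holds at every scale with the same constants.

## 3. Standard facts about forms

These facts are essentially contained in [FH, B1, BDM].

**Lemma 1.**

(a) *If $\|\phi\|_\ell<\infty$ and $f$ is a Schwartz function, then $\phi(f)$ is an operator $D\to D$ whose adjoint extends $\phi^*(\bar f)$. For $j\ge0$,*
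$$\|R^{-j}\phi(f)R^{j+2\ell}\|\le2^{j+\ell}\,\|\phi\|_\ell\max_{i\le j+\ell}\|\partial_t^if\|_1 .\tag{3}$$

(b) *If $\phi$ is $r$-local and $f\in C_c^\infty(x+O_\rho)$, the closure of $\phi(f)$ is affiliated with $\mathfrak A(x+O_{r+\rho})$.*

(c) *Suppose $A_n\in\mathfrak A(r_n)$, $r_n\to0$ and $\limsup\|A_n\|_\ell\le c$. Then $(A_n)$ has cluster points in the topology of pointwise convergence on $D\times D$. Each lies in $\Phi$ and has $\ell$-norm at most $c$.*

(d) *If $X$ is closed, densely defined and affiliated with $\mathcal M$, its truncation $X_c=X1_{[0,c]}(|X|)$ lies in $\mathcal M$. One has $\|X_c\|\le c$ and $(X_c)^*=(X^*)_c$. On the relevant domains, $\|X_c\psi\|\le\|X\psi\|$, $X_c\psi\to X\psi$ as $c\to\infty$, and*
$$\|(X-X_c)\psi\|\le c^{-1}\|X^*X\psi\|.$$

*Proof.* (a) Write $R^{-j}=R^\ell(1+H)^{j+\ell}$ and commute the last factor through, using $[H,\phi(f)]=i\phi(\partial_tf)$.

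(b) Let $B\in\mathfrak A(x+O_{r+\rho})'$, and let $v$ be a smooth probability density with sufficiently small support near $0$. Then $B(v)$ is smooth and commutes with $\phi(z)$ for $z\in\operatorname{supp}f$. Hence $\phi(f)B(v)\chi=B(v)\phi(f)\chi$ for $\chi\in D$. Let $v$ tend to the delta function.

(c) Use weak operator compactness for $R^\ell A_nR^\ell$. Commutation with smooth operators passes to the limit.

(d) Use the polar decomposition and the spectral theorem. ∎

By (d), closed operators affiliated with commuting algebras commute on any common invariant domain. Together with (b) and a partition of unity, this gives locality of the fields in $\Phi$.

## 4. An estimate at a fixed scale

The first lemma says that a state of bounded energy resembles the vacuum on average over a large region. It is the only place where we use the restriction on $d$. The argument is a double commutator estimate in the style of Bogoliubov and Mermin–Wagner; compare also [Bu].

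**Lemma 2.** *There are a constant $c=c(d)$ and probability densities $f_\Lambda$ supported in $O_{\Lambda+1}$, for $\Lambda\ge1$, such that*
$$\big|\langle\psi,F(f_\Lambda)\psi\rangle-\omega(F)\|\psi\|^2\big|\le c\Lambda^{-1/2}\|\psi\|\,\|H^{1/2}\psi\|$$
*for all self-adjoint $F\in\mathfrak A(3)$ with $\|F\|\le1$ and all $\psi\in\operatorname{Dom}H$.*

*Proof.* Normalize $\psi$ and put $\mathcal E=\langle\psi,H\psi\rangle$. Let $W\ge0$ be one of $H$ and $H\pm\mathbf P_j$. Let $X$ be smooth and self-adjoint, and put $X'=i[W,X]$. For real $s$,
$$e^{-isX}We^{isX}=W+\int_0^se^{-is'X}X'e^{is'X}ds'.$$
Therefore
$$0\le\langle\psi,W\psi\rangle+s\langle\psi,X'\psi\rangle+\tfrac12s^2\|[X,X']\|.$$
Since $W\le2H$, the discriminant gives
$$\langle\psi,X'\psi\rangle^2\le4\mathcal E\,\|[X,X']\|.\tag{4}$$

Fix a smooth probability density $f$ supported in $O_1$, and put $B=F(f)$. This operator and its first derivatives lie in $\mathfrak A(4)$, with norms bounded in terms of $d$.

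*The case $d\ge4$.* Put $u(y)=\langle\psi,B(0,y)\psi\rangle$. For real $g\in C_c^\infty(\mathbb R^{d-1})$ take $X=\int g(y)B(0,y)\,dy$. By locality,
$$\|[X,X']\|\le C\iint_{|y-y'|\le8}|g(y)g(y')|\,dy\,dy'\le C\|g\|_2^2 .$$
Apply (4) with $W=H\pm\mathbf P_j$ and subtract the two expectation values. This gives $|\int g\,\partial_ju|\le C\mathcal E^{1/2}\|g\|_2$, so $\|\nabla u\|_2\le C\mathcal E^{1/2}$.

Fix a smooth probability density $q$ supported in the unit ball. Put
$$B_s=\int q(y)B(0,sy)\,dy,\qquad \bar u(s)=\langle\psi,B_s\psi\rangle .$$
By the Cauchy–Schwarz inequality, for $s\ge1$,
$$|\bar u'(s)|\le Cs^{-(d-1)/2}\|\nabla u\|_2\le C\mathcal E^{1/2}s^{-3/2}.\tag{5}$$

*The case $d=1$.* Define $B_s=\int q(t)B(st)\,dt$, with $\bar u$ as before, and put $g_s(t)=s^{-2}t\,q(t/s)$. For $X=B(g_s)$ and $W=H$ we have $X'=-B(g_s')$ and $\bar u'(s)=\langle\psi,X'\psi\rangle$. By antisymmetry,
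$$[X,X']=-\tfrac12\iint\big(g_s(t)g_s'(t')-g_s(t')g_s'(t)\big)\,[B(t),B(t')]\,dt\,dt'.$$
The scalar factor is at most $Cs^{-4}|t-t'|$ in modulus. The integrand vanishes unless $|t|\le s$ and $|t-t'|\le8$. So $\|[X,X']\|\le Cs^{-3}$, and (4) again gives $|\bar u'(s)|\le C\mathcal E^{1/2}s^{-3/2}$.

*The limit $s\to\infty$.* For every local $A$ we have $\|[B_s,A]\|\to0$. Also $B_s\Omega\to P_{\rm inv}B\Omega$, where $P_{\rm inv}$ projects onto the vectors invariant under the translations being averaged. For $d=1$ this limit is $\omega(B)\Omega$.

For $d\ge4$, apply the same two facts to time translates of $B$. They give
$$\langle\Omega,Ae^{itH}P_{\rm inv}B\Omega\rangle=\langle\Omega,BP_{\rm inv}e^{-itH}A\Omega\rangle .$$
The two sides extend boundedly and holomorphically to opposite half-planes, so they are constant. Hence $P_{\rm inv}B\Omega$ is also invariant under time translations, and equals $\omega(B)\Omega$.

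In both cases $B_sA\Omega\to\omega(B)A\Omega$ for local $A$, so $B_s\to\omega(F)1$ strongly. Integrate the bound on $\bar u'$ from $\Lambda$ to $\infty$. Since $B_\Lambda=F(f_\Lambda)$ for a density of the required kind, the lemma follows. ∎

The next proposition is a quantitative Reeh–Schlieder theorem. Its use of a local projection is inspired by Borchers [Bo].

**Proposition 3.** *For $k\in\mathbb N_0$ and $E,\varepsilon>0$ there is $C=C(d,k,E,\varepsilon)$ such that*
$$\|XP_E\|\le\varepsilon\|XR^k\|+C\|X\Omega\|\tag{6}$$
*for every closed $X$ that is affiliated with $\mathfrak A(2)$ and has $D\subset\operatorname{Dom}X$.*

*Proof.* By truncation and rescaling, it suffices to treat bounded $X\in\mathfrak A(1)$.

*Step 1: smoothing.* Choose a smooth probability density $h$ supported in $O_\delta$, where $\delta=\min(1,1/(2E))$. Put $Y=U(h)X^*$ and $b=\|Y\|$. Since $\|(U(x)-1)P_E\|\le E|x|$,
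$$\|XP_E\|\le2e^E\|e^{-H}Y\|,\qquad b\le C_1\|XR^k\|,\tag{7}$$
where $C_1=\|U(h)R^{-k}\|$ depends only on $d,k,E$.

*Step 2: a local projection on whose range $X$ is small.* Put
$$Z=\int_{O_2}(X^*X)(z)\,dz\in\mathfrak A(3),\qquad \kappa=2\omega(Z)=2|O_2|\,\|X\Omega\|^2,\qquad F=1_{[0,\kappa]}(Z).$$
Markov's inequality gives $\omega(F)\ge\frac12$, and this also holds when $\kappa=0$. For $x\in O_1$ and a unit vector $\chi$,
$$\|Y^*U(x)^*F\chi\|\le\int h(z)\|XU(-x-z)F\chi\|\,dz\le\|h\|_2\,\langle F\chi,ZF\chi\rangle^{1/2}.$$
Thus
$$\|FU(x)Y\|\le a:=\|h\|_2\,\kappa^{1/2}\qquad(x\in O_1).\tag{8}$$

*Step 3: analytic continuation.* For each $\Lambda\ge1$ there is $\theta=\theta(d,\Lambda)\in(0,1)$ with
$$\|FU(x)e^{-H}Y\|\le a^\theta b^{1-\theta}\qquad(x\in O_{\Lambda+1}).\tag{9}$$
This is trivial if $a\ge b$, so assume $a<b$. Choose a basis $e_1,\dots,e_d$ of future timelike vectors with sum $(1,0)$. For unit vectors $\chi,\chi'$, the function
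$$\zeta\mapsto\big\langle\chi',FU\big(\textstyle\sum_j\zeta_je_j\big)Y\chi\big\rangle$$
is holomorphic on a product of upper half-planes, continuous up to the boundary, and bounded by $b$. The logarithm of its modulus is at most the product Poisson integral of its boundary values.

The operator in (9) corresponds to $\zeta_j=t_j+i$, with $(t_j)$ in a bounded set. Seen from these points, the real set on which (8) holds has Poisson measure at least some $\theta>0$. This proves (9).

*Step 4: removing $F$.* Apply Lemma 2 to $\psi=e^{-H}Y\chi$ with $\|\chi\|=1$. Both $\|\psi\|$ and $\|H^{1/2}\psi\|$ are at most $b$. Therefore
$$\tfrac12\|\psi\|^2\le\int f_\Lambda(x)\|FU(-x)\psi\|^2dx+c\Lambda^{-1/2}b^2\le a^{2\theta}b^{2-2\theta}+c\Lambda^{-1/2}b^2 .$$
Given $\varepsilon'>0$, choose $\Lambda$ large and then apply Young's inequality. We obtain $\|e^{-H}Y\|\le\varepsilon'b+C(d,\varepsilon')a$. With (7) and $\varepsilon'=\varepsilon/(2e^EC_1)$, this is (6). ∎

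## 5. Proof of Theorem C

We iterate over scales, as in the Campanato method of elliptic regularity. Put $\ell=m+1$. Fix $\lambda\in(0,\frac12)$ with $3(2\lambda)^\ell\le\lambda^{m+1/2}$, and put $E=1/\lambda$.

First let $\phi$ be $1$-local with $\|\phi\|_\ell<\infty$. We have $\|RR_\lambda^{-1}\|\le1$ and $\|(1-P_E)RR_\lambda^{-1}\|\le2\lambda$. Hence
$$\|\phi\|_\ell\le\|P_E\phi P_E\|+2(2\lambda)^\ell\|\phi\|_{\ell,\lambda}.\tag{10}$$
Fix a smooth probability density $f$ supported in $O_{1/(4E)}$. Then $\|P_E(\phi(f)-\phi)P_E\|\le\frac12\|P_E\phi P_E\|$, so
$$\|P_E\phi P_E\|\le2\|\phi(f)P_E\|.$$
By Lemma 1(b), Proposition 3 applies to the closure of $\phi(f)$. Use it with $k=2\ell$. By (3), $\|\phi(f)R^{2\ell}\|\le C_f\|\phi\|_\ell\le C_f\|\phi\|_{\ell,\lambda}$. Also $\|\phi(f)\Omega\|=\|U(f)\phi\Omega\|\le C_f\|R^m\phi\Omega\|$. Choosing $\varepsilon$ small gives
$$\|P_E\phi P_E\|\le(2\lambda)^\ell\|\phi\|_{\ell,\lambda}+C\|R^m\phi\Omega\|.$$

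Insert this in (10), rescale, and use $R_\rho\le\rho^{-1}R$. For an $r$-local form and $r\le\rho\le1$, we get
$$\|\phi\|_{\ell,\rho}\le\lambda^{m+1/2}\|\phi\|_{\ell,\lambda\rho}+C\rho^{-m}\|R^m\phi\Omega\|.$$
Apply this with $\rho=1,\lambda,\dots,\lambda^{j-1}$, where $\lambda^j<r\le\lambda^{j-1}$:
$$\|\phi\|_\ell\le\lambda^{j(m+1/2)}\|\phi\|_{\ell,\lambda^j}+C\sum_{i<j}\lambda^{i/2}\|R^m\phi\Omega\|.$$
Since $\|\phi\|_{\ell,\lambda^j}\le\lambda^{-2\ell}\|\phi\|_{\ell,r}$, this proves (1).

For (2), let $\phi\in\Phi$ with $\|\phi\|_k<\infty$ and $\|R^m\phi\Omega\|<\infty$. Put $m'=\max(m,2k)$. Then $\|\phi\|_{m'+1,r}\le r^{-2k}\|\phi\|_k$. So we may let $r\to0$ in (1) with $m'$ in place of $m$. Doing this at scale $\rho\le1$ gives
$$\|\phi\|_{m'+1,\rho}\le C'\|R_\rho^{m'}\phi\Omega\|=O(\rho^{-m}).$$
Hence $\|P_E\phi P_E\|=O(E^m)$ as $E\to\infty$. A dyadic decomposition of the spectrum of $rH$ now gives
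$$\|\phi\|_{m+1,r}\le C''r^{-m}\sum_{i,j\ge0}2^{-(m+1)(i+j)}\,2^{m\max(i,j)}=O(r^{-m}).$$
We may therefore let $r\to0$ in (1) itself. This gives (2), with the constant of (1). ∎

## 6. Proof of Theorem B

Let $f$ be a smooth probability density supported in $O_1$, and put $f_r(x)=r^{-d}f(x/r)$. By association, the map
$$\sum_iB_i\chi_i\mapsto\sum_iB_i\Psi(f_r)\chi_i\qquad(B_i\in\mathfrak A(r)',\ \chi_i\in D_0)$$
is well defined and symmetric. Its closure $X$ extends $\Psi(f_r)$ and is affiliated with $\mathfrak A(r)$. Moreover,
$$X^*X\Omega=XX^*\Omega=\Psi(f_r)^2\Omega .$$
The four-point function is tempered, so this vector has norm $O(r^{1-N})$ for some $N\in\mathbb N$.

Let $A_r$ be the self-adjoint part of the truncation $X_c$ with $c=r^{-N}$. Lemma 1(d) gives
$$A_r\in\mathfrak A(r),\qquad\|A_r\|\le r^{-N},\qquad\|A_r\Omega-\Psi(f_r)\Omega\|=O(r).\tag{11}$$
Since $|\hat f_r|\le1$, we have $\|R^m\Psi(f_r)\Omega\|\le\nu_m$. Inequality (1), with $m'=\max(m,N)$ in place of $m$, shows that $\|A_r\|_{m'+1}$ is bounded.

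Let $\phi=\phi^*\in\Phi$ be a cluster point along a sequence $r\to0$. Then $\|R^m\phi\Omega\|\le\nu_m$, and (2) gives the asserted bound. For every test function $g$,
$$\phi(g)\Omega=\lim_{r\to0}\Psi(g*f_r)\Omega=\Psi(g)\Omega .$$

Let $g\in C_c^\infty(O)$ be real, $B\in\mathfrak A(O)'$ and $\chi\in D\cap D_0$. Association and Lemma 1(b) give
$$\langle B\Omega,\Psi(g)\chi\rangle=\langle B\Psi(g)\Omega,\chi\rangle=\langle B\phi(g)\Omega,\chi\rangle=\langle B\Omega,\phi(g)\chi\rangle .$$
The space $\mathfrak A(O)'\Omega$ is dense. Indeed, a vector orthogonal to it is orthogonal to $U(x)A\Omega$, for each local $A$, on an open set of $x$. By the spectrum condition it is then orthogonal to $A\Omega$.

Thus $\Psi(g)\chi=\phi(g)\chi$. Linearity and continuity extend this to all Schwartz functions. ∎

## 7. Proof of Theorem A

### 7.1 Radial quantization

The generators $H$, $K$ and the dilations $\mathsf d_\lambda$ generate a subgroup of $G$ that acts on the time axis by real Möbius maps. Write $\alpha_\lambda=\operatorname{Ad}U(\mathsf d_\lambda)$, and let $\mathsf t_x$ denote translation by $x$. We use two known results.

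**(F1)** [BGL, §1 and Theorem 2.3]. The vacuum is cyclic and separating for every $\mathfrak A(gO_1)$. The modular operator $\Delta$ of $\mathfrak A(1)$ satisfies $\Delta^{-is/2\pi}=U(\mathsf k_s)$. Here $\mathsf k_s$ is the one-parameter group preserving $O_1$ that acts on the time axis by
$$\frac{1+\mathsf k_sz}{1-\mathsf k_sz}=e^s\,\frac{1+z}{1-z}.$$

**(F2)** (Lüscher–Mack and Olshanskii; see [LM] and [N, Chapter XI].) Let $\Gamma$ be the semigroup of Möbius maps sending the upper half-plane $\mathbb H$ into itself. A positive energy representation of the universal cover of $PSL_2(\mathbb R)$ extends to a strongly continuous contraction representation of the universal cover of $\Gamma$, holomorphic on the interior. For $b\ge0$, the translation $\mathsf t_{ib}$ is represented by $e^{-bH}$. In the coordinate $w=(z-i)/(z+i)$, the map $\mathsf m_\lambda:w\mapsto\lambda w$ with $0<\lambda\le1$ is represented by $\lambda^L$.

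For $A\in\mathfrak A(1)$ put
$$\xi(A)=\Delta^{1/4}A\Omega .$$
By modular theory, $\xi$ is a normal contraction with dense range. Identity (12) below is a form of an identity of Buchholz, D'Antoni and Longo [BDL].

**Lemma 4.** *There is a contraction $T$, bounded below on each $\mathcal H_S$, such that for $A\in\mathfrak A(1)$ and $0<\lambda\le1$,*
$$\xi(\alpha_\lambda A)=\lambda^L\xi(A),\tag{12}$$
$$e^{-2H}A\Omega=T\xi(A).\tag{13}$$

*Proof.* For $0<\operatorname{Im}s\le\pi/2$, the set $\mathsf k_{-s}\mathbb H$ is a bounded disc containing $0$. Its lowest point is $-i\tan(\operatorname{Im}s/2)$. Hence, for $\lambda<1$, the maps
$$\gamma_1(s)=\mathsf k_s\mathsf d_\lambda\mathsf k_{-s},\qquad\gamma_2(s)=\mathsf t_{2i}\mathsf k_{-s}$$
lie in the interior of $\Gamma$. For real $s$ they lie in $\Gamma$. Lift them continuously from $s=0$. The identities
$$\Delta^{-is/2\pi}\alpha_\lambda(A)\Omega=U(\gamma_1(s))\Delta^{-is/2\pi}A\Omega,\qquad e^{-2H}A\Omega=U(\gamma_2(s))\Delta^{-is/2\pi}A\Omega$$
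hold for real $s$. All terms are continuous on the closed strip and holomorphic inside, so the identities hold at $s=i\pi/2$.

Since $w(\mathsf k_{i\pi/2}z)=-iz$, we have $\gamma_1(i\pi/2)=\mathsf m_\lambda$. The lifts agree by continuity in $\lambda$. This proves (12), and (13) with $T=U(\gamma_2(i\pi/2))$.

Now $\gamma_2(i\pi/2)$ sends $i$ to $2i$, so $T=U(\mathsf d_2)U(\gamma)$ with $\gamma$ fixing $i$. We show that every such $U(\gamma)$ restricts to an invertible operator on $\mathcal H_S$.

By the Schwarz lemma, $\mathsf m_\lambda^{-1}\gamma\mathsf m_\lambda\in\Gamma$. Hence $\|\lambda^{-L}U(\gamma)\eta\|\le\lambda^{-S}\|\eta\|$ for $\eta\in\mathcal H_S$. Letting $\lambda\to0$ shows that $U(\gamma)$ preserves $\mathcal H_S$.

For small $\lambda$, the map $\gamma'=\gamma^{-1}\mathsf m_\lambda$ also lies in $\Gamma$ and fixes $i$. With a suitable lift, $U(\gamma)U(\gamma')=\lambda^L$. So on $\mathcal H_S$ the operator $U(\gamma)$ is surjective and $U(\gamma')$ is injective. The same argument applied to $\gamma'$ shows that $U(\gamma')$ is surjective. Both are therefore invertible. ∎

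For $A\in\mathfrak A(\tau)$ with $\tau\le1$, let $\Delta_\tau$ be the modular operator of $\mathfrak A(\tau)$, and put
$$N_\tau(A)=\|\Delta_\tau^{1/4}A\Omega\|=\|\xi(\alpha_{1/\tau}A)\|=\|\tau^{-L}\xi(A)\|.$$
By (13), $\|P_{1/\tau}A\Omega\|\le e^2N_\tau(A)$. For $A\in\mathfrak A(r)$, decompose $R^mA\Omega$ dyadically in energy up to $1/r$. The remaining part has norm at most $(2r)^m\|A\|$. Inserting the result in (1) gives
$$\|A\|_{m+1}\le C(d,m)\Big(\sup_{r\le\tau\le1}\tau^{m-1}N_\tau(A)+r^m\|A\|\Big).\tag{14}$$

### 7.2 Construction of the fields

Fix $S$, and put $M=2^{S+1}$ and $m=2M+2$. Since $L$ may have continuous spectrum, a single renormalization factor will not isolate a field. We use instead the binomial tails
$$p_n(x)=\sum_{j=n}^{Mn}\binom{Mn}{j}x^j(1-x)^{Mn-j},$$
which are incomplete polynomials in the sense of G. G. Lorentz. They have the following properties.

- The polynomial $p_n$ is divisible by $x^n$, and the absolute values of its coefficients sum to at most $3^{Mn}$.
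- By the law of large numbers, $p_n\to1$ on $[2^{-S},1]$.
- By a union bound, $0\le p_n(x)\le\min\big(1,(2^Mx)^n\big)$ on $[0,1]$.

Considering $s\le M$ and $s>M$ separately, the last property gives
$$\tau^{M-s}p_n(2^{-s})\le1\qquad(s\ge0,\ 2^{-n}\le\tau\le1).\tag{15}$$

Let $\eta\in\mathcal H_S$. Choose $B_n\in\mathfrak A(1)$ with $\xi(B_n)\to\eta$. By starting with zeros and repeating terms, we can arrange that $\|B_n\|\le2^n$. Define
$$A_n=p_n(\alpha_{1/2})B_n\in\mathfrak A(2^{-n}).$$
Then $2^{-nm}\|A_n\|\le2^{-n}$, and $\xi(A_n)=p_n(2^{-L})\xi(B_n)$ by (12). From (15),
$$\sup_{2^{-n}\le\tau\le1}\tau^MN_\tau(A_n)\le\|\xi(B_n)\|,\qquad\tau^{-L}\xi(A_n)\to\tau^{-L}\eta\quad\text{for each fixed }\tau\le1.\tag{16}$$

By (14), $\limsup\|A_n\|_{m+1}\le C\|\eta\|$. Every cluster point $\phi$ of $(A_n)$ lies in $\Phi$, and satisfies $e^{-2H}\phi\Omega=T\eta$ by (13). By (2), this equation determines $\phi$. So $A_n$ converges on $D\times D$ to a field $\phi_\eta$, which is independent of all choices and linear in $\eta$. It satisfies
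$$e^{-2H}\phi_\eta\Omega=T\eta,\qquad\|\phi_\eta\|_{m+1}\le C\|\eta\|.\tag{17}$$

*Bijectivity.* Injectivity follows from Lemma 4. For surjectivity it suffices to consider $\phi=\phi^*\in\Phi$. This is an associated field with $D_0=D$, so it has approximants $A_r$ as in (11). Then
$$T\xi(A_r)=e^{-2H}A_r\Omega\to e^{-2H}\phi\Omega .$$
For $S>N$, (12) gives $\|(1-\Pi_S)\xi(A_r)\|\le r^{S-N}\to0$. Since $T\mathcal H_S$ is closed, $e^{-2H}\phi\Omega=T\eta$ for some $\eta\in\mathcal H_S$. Hence $\phi=\phi_\eta$.

### 7.3 Covariance and energy bounds

Let $h$ range over a compact subset of $Q$. There is $c\ge1$ with $hO_{\tau/c}\subset O_\tau$ for all $\tau\le1$. For large $n$ put
$$A_n^h=U(h)A_nU(h)^*\in\mathfrak A(c2^{-n}).$$
Enlarging a von Neumann algebra extends its Tomita operator. It therefore decreases the modular operator, and its square root, in the sense of forms. Applying this to $\mathfrak A(hO_{\tau/c})\subset\mathfrak A(\tau)$ gives
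$$N_\tau(A_n^h)\le N_{\tau/c}(A_n)\qquad(c2^{-n}\le\tau\le1).$$
By (14) and (16), $\limsup\|A_n^h\|_{m+1}\le Cc^M\|\eta\|$, and $\xi(A_n^h)$ is bounded.

Pass to a subnet along which $A_n^h\to\phi'\in\Phi$ and $\xi(A_n^h)\to\eta'$ weakly. Then $e^{-2H}\phi'\Omega=T\eta'$. By (16),
$$\|\tau^{-L}\eta'\|\le\|(\tau/c)^{-L}\eta\|\le(c/\tau)^S\|\eta\|\qquad(0<\tau\le1).$$
Thus $\eta'\in\mathcal H_S$ and $\phi'=\phi_{\eta'}$.

On $D_G\times D_G$, the operators $A_n^h$ converge to $U(h)\phi_\eta U(h)^*$. The space $D_G$ is dense and invariant under $e^{itH}$, so it is a core for every power of $H$. Forms are therefore determined by their restrictions to $D_G$. Hence $\pi(h)\eta:=\eta'$ defines a representation, and
$$\|\phi_{\pi(h)\eta}\|_{m+1}\le Cc^M\|\eta\|.\tag{18}$$
By (12), $\pi(\mathsf d_\lambda)=\lambda^L$ for $\lambda\le1$, and hence for all $\lambda>0$. This proves part 2.

Part 3 follows from (17), since dilation covariance gives $\|P_E\phi_\eta P_E\|=\|P_1\phi_{E^L\eta}P_1\|$.

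### 7.4 The fields generate the net

By translation and dilation covariance, it suffices to treat $O_1$. Let $\mathcal B\subset\mathfrak A(1)$ be the von Neumann algebra generated by the closures of all $\phi_\eta(f)$ with $\operatorname{supp}f\subset O_1$.

Let $\mathcal U=\{g\in G:g0\in O_1\}$. Each $g\in\mathcal U$ is uniquely a product $\mathsf t_xh$ with $x\in O_1$ and $h\in Q$, both depending continuously on $g$. For $u\in C_c^\infty(\mathcal U)$ define, using Haar measure,
$$\phi_\eta[u]=\int u(g)\,\phi_{\pi(h)\eta}(x)\,dg .$$
On $D_G$ the form $\phi_{\pi(h)\eta}(x)$ equals $U(g)\phi_\eta U(g)^*$. By (18) it is locally bounded in $\|\cdot\|_{m+1}$, so it is also weakly continuous in $g$ on $D\times D$. Thus $\|\phi_\eta[u]\|_{m+1}\le C_{\eta,\operatorname{supp}u}\|u\|_1$.

Conjugating $\phi_\eta[u]$ by $U(g')$ amounts to translating $u$ on the left, as long as the support stays in $\mathcal U$. In particular, a commutator with $H$ acts as a derivative on $u$. As in Lemma 1(a), both $\phi_\eta[u]$ and its adjoint form are operators $D\to D$.

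*Affiliation.* Let $B\in\mathcal B'$, and let $v$ be a smooth probability density supported in $O_\delta$. Then $B(v)$ commutes with every $\phi_\zeta(f)$ with $\operatorname{supp}f\subset O_{1-\delta}$. Hence it commutes with every $\phi_\zeta(x)$ with $x\in O_{1-\delta}$. For small $\delta$ it therefore commutes with $\phi_\eta[u]$. Letting $\delta\to0$ shows that the closure of $\phi_\eta[u]$ is affiliated with $\mathcal B$.

Let $V$ be the span of all vectors $\phi_\eta[u]\Omega$. By Lemma 1(d), $V$ lies in the closure of $\mathcal B\Omega$ in the graph norm of the Tomita operator $J\Delta^{1/2}$ of $\mathfrak A(1)$. By (F1), $V$ is invariant under $\Delta^{it}$, because $\mathsf k_s\mathcal U=\mathcal U$.

*Density of $V$.* Suppose $\psi\perp V$. Then $\langle\psi,e^{itH}\phi_\eta[u]\Omega\rangle=0$ for small $t$. Since $H\ge0$, it follows that $\langle e^{-2H}\psi,\phi_\eta[u]\Omega\rangle=0$. Let $u$ tend to the delta function at the identity. By (17), $\psi\perp T\mathcal H_{\rm fin}$, and so $\psi\perp T\mathcal H$. By (13), $T$ has dense range. Thus $\psi=0$.

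A dense subspace of $\operatorname{Dom}\Delta^{1/2}$ that is invariant under $\Delta^{it}$ is a core for $\Delta^{1/2}$. So $\mathcal B\Omega$ is a core, and $\mathcal B$ has the same Tomita operator as $\mathfrak A(1)$. Then
$$\mathcal B'=J\mathcal BJ\subset J\mathfrak A(1)J=\mathfrak A(1)',$$
which gives $\mathcal B=\mathfrak A(1)$. This proves part 1.

### 7.5 The expansion

Let $A=\alpha_r(A_0)\in\mathfrak A(r)$ with $\|A\|\le1$, and put
$$\phi=A-\phi_{\Pi_S\xi(A)}=\alpha_r\big(A_0-\phi_{\Pi_S\xi(A_0)}\big).$$
This form is $r$-local, and $\|\phi\|_{m+1,r}\le C$ by (17). For $r\le\tau\le1$, equations (12), (13) and (17) give
$$\|e^{-2\tau H}\phi\Omega\|=\|T(r/\tau)^L(1-\Pi_S)\xi(A_0)\|\le(r/\tau)^S .$$
Thus $\|P_E\phi\Omega\|\le e^2(Er)^S$ for $1\le E\le1/r$. At higher energies,
$$\|R^{m+1}(1-P_{1/r})\phi\Omega\|\le(2r)^{m+1}\|R_r^{m+1}\phi\Omega\|\le Cr^{m+1}.$$
Since $m>S$, dyadic summation gives $\|R^{m+1}\phi\Omega\|\le Cr^S$. Inequality (1), with $m+1$ in place of $m$, yields $\|\phi\|_{m+2}\le Cr^S$. This proves part 4. ∎

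## 8. A consequence, and the limits of the results

**Operator product expansions.** Suppose $d\ge4$ and every $\mathcal H_S$ is finite-dimensional. Then the fields form finite multiplets, and $A\mapsto\phi_{\Pi_S\xi(A)}$ is a normal map of finite rank. Part 4 of Theorem A is then the microscopic phase space condition of [B1]. That condition is therefore automatic for these nets, and the asymptotic operator product expansions derived from it in [B2] exist.

**Theorems B and C fail for $d=3$.** Consider the free massless scalar field in $2+1$ dimensions. Take coherent states whose amplitudes $a$ are compactly supported in $0<|k|\le1$ and satisfy $\int|k||a|^2d^2k\le1$. Each moment of $H$ is uniformly bounded on these states. The expectation of $\phi(0)$ is proportional to $\operatorname{Re}\int a(k)|k|^{-1/2}d^2k$. It is unbounded over these states, because $\int_{|k|\le1}|k|^{-2}d^2k=\infty$. So no $H$-bound holds.

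This paper does not decide whether all conformal nets in $d=3$, or all non-chiral ones in $d=2$, are generated by Wightman fields.
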